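\documentclass[aps,pra,onecolumn,nofootinbib]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Ot}{\widetilde O}
\newcommand{\av}{{\rm av}}
\newcommand{\sump}{\sideset{}{'}\sum}
\allowdisplaybreaks

\begin{document}

\title{Rigorous bounds on the equation of state of the strongly interacting two-dimensional Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equation of state of the attractive two-dimensional (2D) Fermi gas is known from quantum Monte Carlo simulations and from formal perturbation theory. Here we bound it analytically at $T=0$, for zero-range interactions and in the thermodynamic limit. We first show that the renormalization of the contact coupling can be written as an exact many-body sum of squares. We then derive a closed-form lower bound on the energy in the BEC-BCS crossover. It improves on the best available bound whenever $\eta=\ln(k_Fa_{\rm 2D})>\ln2-\gamma\approx0.12$, and it is exact to first order in $1/\eta$. Next, we prove matching upper and lower bounds at second order, so that
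$E/(NE_{\rm FG})=1-1/\eta+(3/4+\gamma-2\ln2)/\eta^2+o(\eta^{-2})$
holds for the true ground state, with no assumption about pairing or nodal surfaces. Finally, we obtain the leading behavior of Tan's contact.
\end{abstract}

\maketitle

\section{Introduction}

Experiments with ultracold atoms can confine a two-component Fermi gas to a plane and tune its attraction from the Bardeen-Cooper-Schrieffer (BCS) regime to the Bose-Einstein condensation (BEC) regime~\cite{Levinsen,Makhalov}. When the range of the force is negligible, the energy per particle in units of the free-gas value $E_{\rm FG}$ is a universal function $f(\eta)$ of the interaction strength $\eta=\ln(k_Fa_{\rm 2D})$.

Mean-field theory gives $E/N=E_{\rm FG}+\epsilon_b/2$, where $\epsilon_b<0$ is the dimer energy~\cite{Randeria}. Bertaina and Giorgini found much lower energies with fixed-node diffusion Monte Carlo (DMC)~\cite{Bertaina}. Galea, Dawkins, Gandolfi, and Gezerlis lowered them further by optimizing the pairing function~\cite{Galea}, and Ref.~\cite{Schonenberg} refined this approach. Auxiliary-field quantum Monte Carlo (AFQMC) supplies the numerical benchmark~\cite{Shi}. All of these calculations treat finite systems, and DMC bounds the energy only from above. At large $\eta$ the data are joined to a series in $1/\eta$, which has been calculated to second order~\cite{Engelbrecht,He} and beyond~\cite{Beane}. That series is formal: it expands about a Fermi sea that is unstable to pairing, and it has no estimate of the remainder.

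Much less has been proved. For repulsive potentials, Lieb, Seiringer, and Solovej established the first-order term~\cite{LSS}. The second-order (Huang-Yang) term is now proved in three dimensions~\cite{GHNS}. In 2D, Hainzl, Saxler, and Seiringer obtained it as an upper bound~\cite{HSS}. These works assume a nonnegative potential. For the attractive zero-range gas, even stability was settled only recently, when Goto proved $E\ge\epsilon_b\sqrt{N_\uparrow N_\downarrow}$ using spin-reflection positivity~\cite{Goto}. This is the best lower bound known to us. It contains no Fermi pressure, so in the BCS limit it gives only $f\ge0$.

In this work we prove a lower bound that retains the Fermi pressure, Eq.~(\ref{eq:thm1}), and we prove the second-order equation of state (EOS) from both sides, Eq.~(\ref{eq:thm2}). To our knowledge, not even the leading term $f\to1$ had been established for this gas. Sections~\ref{sec:free}--\ref{sec:many} set up the free gas, the two-body input, and the many-body problem. Section~\ref{sec:method} derives the operator identity behind both results. The crossover bound is obtained and compared with earlier work in Sec.~\ref{sec:eos}. The BCS regime and the contact are treated in Sec.~\ref{sec:bcs}.

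\section{2D non-interacting Fermi gas}
\label{sec:free}

We use units with $\hbar^2/2m=k_F=1$, so that $E_{\rm FG}=1/2$. A periodic square of side $L$ holds $N/2$ fermions of each spin, and $\rho=N/2L^2\to1/4\pi$ as $L\to\infty$. The operators $a_{k\sigma}$ annihilate plane waves with $k\in(2\pi/L)\mathbb Z^2$ and $|k|\le\Lambda$. Throughout, $C$ denotes constants independent of $L$, $\Lambda$, and $\eta$.

Let $\mathcal F$ be a set of $N/2$ wave vectors of smallest length, and let $\mu\to1$ be the largest $k^2$ in it. Filling $\mathcal F$ with both spins gives a state $\Omega$ of kinetic energy $E_0$. It is annihilated by four species of fermion operators, two for particles and two for holes:
\begin{equation}
c_{1,k}=a_{k\uparrow},\quad c_{2,k}=a_{k\downarrow}\quad(k\notin\mathcal F),\qquad
c_{3,k}=a^\dagger_{-k\downarrow},\quad c_{4,k}=a^\dagger_{-k\uparrow}\quad(-k\in\mathcal F).
\end{equation}
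We write $\alpha=(i,k)$. For each spin there are equally many particles and holes.

Given a small $\tau>0$, define $e_k=\max(|k^2-\mu|,\tau)$. Once $L$ is large, at most $CsL^2$ modes have $e_k\le s$, for every $s>0$. The exclusion principle then gives
\begin{equation}
\sum_{k\sigma}k^2a^\dagger_{k\sigma}a_{k\sigma}=E_0+\sum_\alpha e_\alpha c^\dagger_\alpha c_\alpha+O(\tau^2L^2).
\label{eq:kin}
\end{equation}
For a real multiplier $m_k$ on the modes of species $i$, set
\begin{equation}
c_i[m](x)=\frac1L\sum_km_ke^{ik\cdot x}c_{i,k},\qquad
G_i[m](x)=\frac1{L^2}\sum_km_ke^{ik\cdot x},\qquad
|m|_2^2=\frac1{L^2}\sum_km_k^2 .
\end{equation}
The operator norm of $c_i[m](x)$ and the $L^2$ norm of $G_i[m]$ both equal $|m|_2$. We let $v_s$ denote the multiplier $\exp(-se_k)$ and abbreviate $c_i(x,s)=c_i[v_s](x)$. Mode counting yields
\begin{equation}
|v_s|_2^2\le \frac{Ce^{-\tau s}}{s}\quad\text{in general},\qquad
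|v_s|_2^2\le \frac{Ce^{-\tau s}}{1+s}\quad\text{on a disk of bounded radius}.
\label{eq:norms}
\end{equation}
The second form applies in particular to holes. For a vector $\Phi(x)$ that depends on position, we write $\|\Phi\|_\av^2=L^{-2}\int dx\,\|\Phi(x)\|^2$.

\section{Two-body scattering}
\label{sec:two}

A zero-range attraction in 2D has a single bound state, with $\epsilon_b=-4\hbar^2/(ma_{\rm 2D}^2e^{2\gamma})$, where $\gamma$ is Euler's constant. In our units
\begin{equation}
\epsilon_b=-2e^{-2\zeta},\qquad \zeta=\eta+\gamma-\ln2 .
\end{equation}
A contact interaction of strength $-g$ reproduces this energy if
\begin{equation}
\frac1g=\int_{|k|\le\Lambda}\frac{d^2k}{(2\pi)^2}\,\frac1{2k^2-\epsilon_b}=\frac1{8\pi}\ln\big(1+\Lambda^2e^{2\zeta}\big).
\label{eq:g}
\end{equation}
We will compare $1/g$ with momentum sums whose terms are bounded, piecewise smooth, and $O(k^{-2})$, with gradient $O(|k|^{-3})$. The difference between such a sum and its integral vanishes as $L\to\infty$, uniformly in $\Lambda$.

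\section{Interacting many-body problem}
\label{sec:many}

With $\psi_\sigma(x)=L^{-1}\sum_ke^{ik\cdot x}a_{k\sigma}$, the Hamiltonian is
\begin{equation}
H=\sum_{k\sigma}k^2a^\dagger_{k\sigma}a_{k\sigma}-gV_0,\qquad
V_0=\int dx\,\psi^\dagger_\uparrow\psi^\dagger_\downarrow\psi_\downarrow\psi_\uparrow .
\end{equation}
Let $E$ be its lowest eigenvalue for $N_\uparrow=N_\downarrow=N/2$. By $f(\eta)$ we mean any limit point of $E/(NE_{\rm FG})$ as $L,\Lambda\to\infty$ at fixed $\eta$. Our estimates require only that $L$ and $\Lambda$ each exceed a threshold, so they cover every order of these limits. In particular, the range may be sent to zero first. At finite $L$ and $\Lambda$ all operators are finite matrices.

\section{Sum-of-squares method}
\label{sec:method}

\emph{The identity.} Choose arbitrary rates $r_k\ge0$ and smooth the fields over a time $t$:
\begin{equation}
\psi_{\sigma t}(x)=\frac1L\sum_ke^{-tr_k}e^{ik\cdot x}a_{k\sigma},\qquad
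D_{\sigma t}=-\partial_t\psi_{\sigma t},\qquad
\nu_{\sigma t}=\psi^\dagger_{\sigma t}\psi_{\sigma t},\qquad
V_t=\int dx\,\nu_{\uparrow t}\nu_{\downarrow t}.
\end{equation}
Define a running coupling by
\begin{equation}
\frac1{g_t}=\frac1g-\int_0^t\chi(s)\,ds,\qquad
\chi(t)=\{\psi_{\sigma t}(x),\psi^\dagger_{\sigma t}(x)\}=\frac1{L^2}\sum_ke^{-2tr_k},
\end{equation}
and let $b_{\sigma t}=D_{\sigma t}-\frac12g_t\,\nu_{\bar\sigma t}\psi_{\sigma t}$, where $\bar\sigma$ is the opposite spin. For any $t_*$ with $1/g_{t_*}>0$,
\begin{equation}
\sum_{k\sigma}r_k\big(1-e^{-2t_*r_k}\big)a^\dagger_{k\sigma}a_{k\sigma}-gV_0=-g_{t_*}V_{t_*}+B,
\qquad
B=2\sum_\sigma\int_0^{t_*}\!dt\int dx\;b^\dagger_{\sigma t}b_{\sigma t}\ge0 .
\label{eq:sos}
\end{equation}

To prove this, note that the exclusion principle gives $\nu_{\sigma t}^2=\chi\,\nu_{\sigma t}$, and that $D^\dagger\psi+\psi^\dagger D=-\partial_t\nu$. Hence
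\begin{equation}
b^\dagger_{\sigma t}b_{\sigma t}=D^\dagger_{\sigma t}D_{\sigma t}+\tfrac12g_t\,\nu_{\bar\sigma t}\,\partial_t\nu_{\sigma t}+\tfrac14g_t^2\chi\,\nu_{\uparrow t}\nu_{\downarrow t}.
\end{equation}
Since $\partial_tg_t=g_t^2\chi$, it follows that
\begin{equation}
2\sum_\sigma\int dx\,b^\dagger_{\sigma t}b_{\sigma t}=2\sum_{k\sigma}r_k^2e^{-2tr_k}a^\dagger_{k\sigma}a_{k\sigma}+\partial_t(g_tV_t).
\end{equation}
Integration over $t$ gives Eq.~(\ref{eq:sos}). Part of the kinetic energy has thus turned the bare interaction into a soft one, and the entire remainder is nonnegative.

\emph{Cubic operators.} In Sec.~\ref{sec:bcs} we also use $X^\dagger X\le\{X,X^\dagger\}$ for cubic $X$, a device we take from Refs.~\cite{Hastings,CHN,GHNS}. Let $X(y)=c_i[m_i]c_j[m_j]c_l[m_l](y)$ involve three distinct species, and let $X'$ be the same product with multipliers $m'$. Put $\Delta_i=G_i[m_im_i'](y-y')$ and $N_i=c_i[m_i']^\dagger(y')\,c_i[m_i](y)$. Bilinears of different species commute, so
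\begin{equation}
\{X(y),X'(y')^\dagger\}=\prod(\Delta-N)+\prod N
=\Delta_i\Delta_j\Delta_l-\sum_{\rm cyc}\Delta_i\Delta_jN_l+\sum_{\rm cyc}\Delta_iN_jN_l .
\label{eq:anti}
\end{equation}
Take $m'=m$ and integrate against $F(y)\overline{F(y')}$. The terms $-\Delta\Delta N$ are nonpositive, because $\Delta_i\Delta_j$ has nonnegative Fourier coefficients. In the last sum, $N_jN_l=(c_jc_l)^\dagger(y')\,c_jc_l(y)$, and Plancherel's theorem bounds convolution with $\Delta_i$ by $\sup m_i^2$. The Fourier transform of $\Delta_i\Delta_j\Delta_l$ is at most $(\sup m_i^2)|m_j|_2^2|m_l|_2^2$. Therefore
\begin{equation}
\Big\|\int dy\,F(y)X(y)\Big\|\le C\|F\|_{L^2}\sum_{\rm cyc}\big(\sup|m_i|\big)\,|m_j|_2\,|m_l|_2 .
\label{eq:cubic}
\end{equation}

\section{Equation of state in the crossover}
\label{sec:eos}

\textbf{Theorem 1.} \emph{Let $\eta>\ln2-\gamma$, and let $W>1$ solve $W+\ln W=1+2(\eta+\gamma-\ln2)$. Then}
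\begin{equation}
f(\eta)\ \ge\ 1-\frac2W-\frac1{W^2}\ >\ \frac{\epsilon_b}{2E_{\rm FG}} .
\label{eq:thm1}
\end{equation}

\emph{Proof.} Suppose that all $r_k>0$ and $L^{-2}\sum_k(2r_k)^{-1}<1/g$. Then $g_t$ stays bounded while $V_t\to0$. Sending $t_*\to\infty$ in Eq.~(\ref{eq:sos}) gives
\begin{equation}
H\ge\sum_{k\sigma}(k^2-r_k)\,a^\dagger_{k\sigma}a_{k\sigma}.
\label{eq:onebody}
\end{equation}
Choose $r_k=d+(k^2-z)_+$ with $d>0$ and $z\ge0$. By Eq.~(\ref{eq:g}), the hypothesis holds for large $L$ and $\Lambda$ provided that
\begin{equation}
z/d<\ln d+2\zeta .
\label{eq:cond}
\end{equation}
Now $k^2-r_k=z-d-(z-k^2)_+$, and each occupation number is at most one. Since $(2/N)\sum_k(z-k^2)_+\to z^2/2$, we obtain
\begin{equation}
f\ge2(z-d)-z^2 .
\end{equation}
Take $d=1/W$ and let $z$ increase to $1-1/W$, as Eq.~(\ref{eq:cond}) permits. This gives the first inequality.

For the second, note that $\epsilon_b/2E_{\rm FG}=-2e^{1-W}/W$. With $q=W-1$, the difference of the two sides is $[q^2-2+2(1+q)e^{-q}]/W^2$. The bracket vanishes at $q=0$ and has derivative $2q(1-e^{-q})>0$. \hfill$\square$

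The choice $z=0$, $d\downarrow e^{-2\zeta}$ gives $E/N\ge\epsilon_b/2$ for every $\eta$, which is Goto's bound for equal populations. Proposition 2.1 of Ref.~\cite{Goto} is the lattice counterpart of Eq.~(\ref{eq:onebody}) for that choice. The gain in Theorem 1 comes from flattening $r_k$ at low momenta, where the exclusion principle limits the cost. It sets in at $\zeta=0$, which is also where the mean-field chemical potential changes sign.

Table~\ref{tab} compares the bounds with published AFQMC energies. At $\eta=2.35$, the distance from the best lower bound to the AFQMC value falls from $0.60\,E_{\rm FG}$ to $0.13\,E_{\rm FG}$. At large $\eta$ we have $W=2\eta+O(\ln\eta)$, so Eq.~(\ref{eq:thm1}) reads $f\ge1-1/\eta-O(\eta^{-2}\ln\eta)$.

\begin{table}[h]
\caption{Energy per particle in units of $E_{\rm FG}$. The AFQMC entries are rounded from Table II of Ref.~\cite{Shi}. The other columns are values of closed formulas.}
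\label{tab}
\begin{ruledtabular}
\begin{tabular}{crrrr}
$\eta$ & Bound of Ref.~\cite{Goto} & Theorem 1 & AFQMC & Mean field\\
\hline
0.3466 & $-1.261$ & $-1.255$ & $-1.028$ & $-0.261$\\
0.8466 & $-0.464$ & $-0.376$ & $-0.137$ & $0.536$\\
1.3466 & $-0.171$ & $0.054$ & $0.257$ & $0.829$\\
2.3466 & $-0.023$ & $0.447$ & $0.573$ & $0.977$\\
3.3466 & $-0.003$ & $0.620$ & $0.700$ & $0.997$\\
6.3466 & $0.000$ & $0.811$ & $0.843$ & $1.000$\\
\end{tabular}
\end{ruledtabular}
\end{table}

\section{Equation of state in the BCS regime}
\label{sec:bcs}

\textbf{Theorem 2.} \emph{There is a constant $C$ such that, for all sufficiently large $\eta$,}
\begin{equation}
-C\frac{(\ln\eta)^C}{\eta^{5/2}}\ \le\ f(\eta)-\left[1-\frac1\eta+\frac{3/4+\gamma-2\ln2}{\eta^2}\right]\ \le\ C\frac{(\ln\eta)^C}{\eta^{3}} .
\label{eq:thm2}
\end{equation}

We first stop the flow of Sec.~\ref{sec:method} at a short time, which leaves a weak and soft interaction. Dropping $B$ then leads to the lower bound, and a trial state with small $\langle B\rangle$ gives the upper bound. The coefficient is evaluated last. In this section $X\lesssim Y$ and $X=\Ot(Y)$ mean $|X|\le C(\ln\eta)^CY$, for $L$ and $\Lambda$ above an $\eta$-dependent threshold.

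\subsection{Reduction to a soft interaction}

Set $\tau=\eta^{-2}$. Apply Eq.~(\ref{eq:sos}) with $t_*=\tau$, taking $r_k=e_k$ outside $\mathcal F$ and $r_k=0$ inside. Then
\begin{equation}
\psi_{\uparrow t}(x)=c_1(x,t)+c_4^\dagger(x,0),\qquad
\psi_{\downarrow t}(x)=c_2(x,t)+c_3^\dagger(x,0).
\end{equation}
Using $\int_0^Y(1-e^{-y})\,dy/y=\ln Y+\gamma+o(1)$, we find that $\lambda=g_\tau$ obeys
\begin{equation}
8\pi/\lambda=2\zeta+\ell+O(\tau),\qquad \ell=-\gamma-\ln(2\tau).
\label{eq:lambda}
\end{equation}
Thus $\lambda\sim4\pi/\eta$ is positive, and $\tau$ is of order $\lambda^2$.

Let $u_\alpha=\exp(-\tau e_\alpha)$ for particles and $u_\alpha=1$ for holes, and put $w_\alpha=e_\alpha u_\alpha^2$. Mode counting gives
\begin{equation}
L^{-2}\sum_\alpha u_\alpha^2/e_\alpha\lesssim1 .
\label{eq:log}
\end{equation}
Equations (\ref{eq:kin}) and (\ref{eq:sos}) combine into
\begin{equation}
H=E_0+K-\lambda V_\tau+B+O(\tau^2L^2),\qquad K=\sum_\alpha w_\alpha c_\alpha^\dagger c_\alpha .
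\label{eq:reduced}
\end{equation}

To normal order $V_\tau$, write $c_i$ for $c_i[u](x)$. Then $\nu_{\sigma\tau}=\rho+\delta_\sigma+\beta_\sigma+\beta_\sigma^\dagger$, where $\delta_\uparrow=c_1^\dagger c_1-c_4^\dagger c_4$, $\beta_\uparrow=c_4c_1$, and likewise for spin down with species $2,3$. Because particles and holes are equally numerous,
\begin{gather}
V_\tau=\rho^2L^2-\rho M+Q+Q^\dagger+R,\qquad
M=\sum_\alpha(1-u_\alpha^2)c_\alpha^\dagger c_\alpha\ge0,\label{eq:V}\\
Q=\int dx\,c_4c_3c_2c_1,\qquad
R=\int dx\,\big[\delta_\uparrow\delta_\downarrow+(\beta_\uparrow^\dagger\beta_\downarrow+\delta_\uparrow\beta_\downarrow+\delta_\downarrow\beta_\uparrow+{\rm H.c.})\big].\nonumber
\end{gather}

For a normalized state $\Psi$, let $\kappa=\langle K\rangle/L^2$. If $i\ne j$ and $|m|,|m'|\le u$, then
\begin{equation}
\|c_i[m]c_j[m']\Psi\|_\av^2\lesssim\kappa .
\label{eq:pair}
\end{equation}
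To see this, write the product as $-\int_0^\infty dt\,\partial_t\big(c_i[mv_t]c_j[m'v_t]\big)$. In each of the two terms, move the differentiated field to the right and bound the other by its operator norm. The Cauchy-Schwarz inequality in $t$ bounds each term by $(L^{-2}\sum u_\alpha^2/2e_\alpha)^{1/2}(\kappa/2)^{1/2}$, and Eq.~(\ref{eq:log}) applies.

Equation (\ref{eq:pair}) controls the terms $\delta\delta$ and $\beta^\dagger\beta$ of $R$ directly. In the terms $\delta\beta$ we first bound the hole field of $\beta$ by its norm $\rho^{1/2}$. This gives
\begin{equation}
|\langle R\rangle|/L^2\lesssim\kappa+\kappa^{1/2}\max_i\|c_i[u]\Psi\|_\av .
\label{eq:R}
\end{equation}

We also need three versions of the second-order sum. Let $\sum'$ denote $L^{-6}$ times the sum over one mode of each species with $k_1+k_2+k_3+k_4=0$. With $\omega=e_1+e_2+e_3+e_4$ and $\tilde\omega=w_1+w_2+w_3+w_4$, define
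\begin{equation}
S=\sump\frac{u_1u_2}{\omega},\qquad S_-=\sump\frac{u_1^2u_2^2}{\tilde\omega},\qquad S_+=\sump\frac{\tilde\omega}{\omega^2}.
\end{equation}
These satisfy
\begin{equation}
S\lesssim1,\qquad S_\pm\le S+\Ot(\lambda).
\label{eq:S}
\end{equation}
The first bound follows from Eq.~(\ref{eq:log}). For the second, let $\varepsilon=\min(e_1,e_2)$ and $\bar u=e^{-\tau\varepsilon}$. We have
\[
\min(u_1,u_2)^2\,\omega\le\tilde\omega\le\bar u^2\omega+C\min(1,\tau\varepsilon).
\]
Hence $S_\pm\le\sum'\bar u^2/\omega+\Ot(\tau)$. Since $|k_1+k_2|\le2\sqrt\mu$, we also have $|e_1-e_2|\le C\sqrt{1+\varepsilon}$, and so $\bar u^2-u_1u_2\le C\tau\sqrt{1+\varepsilon}\,e^{-2\tau\varepsilon}$. Dividing by $\omega\ge\varepsilon$ and summing gives $\Ot(\tau^{1/2})=\Ot(\lambda)$.

\subsection{Lower bound}

Let $\tilde c_i(y,s)=c_i[u\,e^{-sw}](y)$, and define
\begin{equation}
\tilde A=\int_0^\infty\!ds\int dy\;\tilde c_4\tilde c_3\tilde c_2\tilde c_1(y,s),\qquad \tilde T_\alpha=[c_\alpha,\tilde A^\dagger].
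\end{equation}
The momentum kernel of $\tilde A$ is $u_1u_2/\tilde\omega$. Therefore $Q^\dagger=[K,\tilde A^\dagger]=\sum_\alpha w_\alpha c_\alpha^\dagger\tilde T_\alpha$, and in any state
\begin{equation}
|\langle Q\rangle|^2\le\langle K\rangle\sum_\alpha w_\alpha\langle\{\tilde T_\alpha^\dagger,\tilde T_\alpha\}\rangle .
\label{eq:CS}
\end{equation}
The sum over the modes of species $i$ is an integral over $y,y',s,s'$. Its integrand is the anticommutator (\ref{eq:anti}) of the other three species, multiplied by $G_i[wu^2e^{-(s+s')w}](y-y')$. There are three kinds of terms.

The fully contracted terms add up to $L^2S_-$. The terms with one factor $N$ are nonpositive, because their kernels are positive combinations of functions $e^{iq\cdot(y-y')}e^{-(s+s')a}$. In a term with two factors $N$, the kernel is $G_i[wu^2e^{-tw}]\,G_j[u^2e^{-tw}]$ with $t=s+s'$. By $we^{-tw/2}\le1/t$ and Cauchy-Schwarz, its Fourier transform is at most $\Gamma(t)/t$, where $\Gamma(t)=L^{-2}\sum_\alpha u_\alpha^4e^{-tw_\alpha}$. Moreover,
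\[
\int_0^\infty\!\!\int_0^\infty ds\,ds'\,\frac{\Gamma(s+s')}{s+s'}=\int_0^\infty\Gamma(t)\,dt=L^{-2}\sum_\alpha\frac{u_\alpha^2}{e_\alpha}\lesssim1 .
\]
Plancherel's theorem and Eq.~(\ref{eq:pair}) thus bound these terms by $\Ot(\kappa L^2)$. Equation (\ref{eq:CS}) becomes
\begin{equation}
|\langle Q\rangle|/L^2\le(\kappa S_-)^{1/2}+\Ot(\kappa).
\end{equation}

Modes with $e_\alpha\le\lambda$ number at most $C\lambda L^2$, and all others have $u_\alpha^2\le w_\alpha/\lambda$. Hence $\|c_i[u]\Psi\|_\av^2\le C\lambda+\kappa/\lambda$, and Eq.~(\ref{eq:R}) gives
\[
\lambda|\langle R\rangle|/L^2\lesssim\lambda^{1/2}\kappa+\lambda^{3/2}\kappa^{1/2}\lesssim\lambda^{1/2}\kappa+\lambda^{5/2}.
\]
Dropping $B\ge0$ and $\lambda\rho M\ge0$, we find for every state
\begin{align}
\frac{\langle H\rangle-E_0}{L^2}&\ge-\lambda\rho^2+\big[1-\Ot(\lambda^{1/2})\big]\kappa-2\lambda(\kappa S_-)^{1/2}-\Ot(\lambda^{5/2})\nonumber\\
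&\ge-\lambda\rho^2-\lambda^2S-\Ot(\lambda^{5/2}).
\label{eq:lower}
\end{align}
In the last step we minimized over $\kappa$ and used Eq.~(\ref{eq:S}).

\subsection{Upper bound}

Our trial state is of the type used for repulsive gases in Refs.~\cite{GHNS,HSS}, from which we also take the integral representation of the energy denominator:
\begin{equation}
\Psi_\theta=U_\theta\Omega,\qquad U_\theta=e^{\theta\lambda(A^\dagger-A)},\qquad
A=\int_0^\infty\!ds\int dy\;c_4c_3c_2c_1(y,s).
\end{equation}
Here $0\le\theta\le1$, and we evaluate the energy of $\Psi=\Psi_1$. Its kinetic and interaction energies are not separately bounded as $\Lambda\to\infty$, but Eq.~(\ref{eq:reduced}) has already carried out the cancellation between them.

The operator $U_\theta$ conserves $N_\uparrow$, $N_\downarrow$, and momentum. Norms of the form $\|O(x)\Psi_\theta\|$, with $O(x)$ translation covariant, are therefore independent of $x$ and equal to their averages. We write $Z_s(x)=c_3^\dagger(x,s)c_4^\dagger(x,s)$, and we use repeatedly
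\begin{equation}
[O,U_\theta]=\lambda\int_0^\theta d\theta'\;U_{\theta-\theta'}\,[O,A^\dagger-A]\,U_{\theta'} .
\label{eq:duhamel}
\end{equation}

\emph{Particle fields.} A particle annihilator commutes with $A$, while
\begin{equation}
T[m](x)\equiv[c_1[m](x),A^\dagger]=\int_0^\infty\!ds\int dy\;G_1[mv_s](x-y)\,c_2^\dagger(y,s)Z_s(y).
\label{eq:T}
\end{equation}
The same formula holds for $c_2$, with $-c_1^\dagger$ in place of $c_2^\dagger$. Equations (\ref{eq:norms}), (\ref{eq:cubic}), and (\ref{eq:duhamel}) give, for $i=1,2$,
\begin{equation}
\|T[m]\|\le CJ[m],\qquad
\|c_i[m]\Psi_\theta\|\le\|[c_i[m],U_\theta]\|\le C\lambda J[m],\qquad
J[m]=\int_0^\infty\frac{|mv_s|_2\,ds}{\sqrt{s(1+s)}} .
\label{eq:J}
\end{equation}
In particular, $J[v_t]\le C(1+|\ln t|)$.

We also need single modes. Define
\[
X_k[m_2,m_3,m_4]=\frac1L\int dy\,e^{-ik\cdot y}\,c_2[m_2]^\dagger c_3[m_3]^\dagger c_4[m_4]^\dagger(y).
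\]
Only particle momenta in the disk $|k_2+k|\le2\sqrt\mu$ contribute, so we may restrict $m_2$ to it. Equation (\ref{eq:cubic}) then gives
\begin{equation}
\|X_k[m_2,m_3,m_4]\|\le C\sup|m_2|\,\sup|m_3|\,\sup|m_4| .
\label{eq:Xk}
\end{equation}
For $T_k=[c_{1,k},A^\dagger]=\int_0^\infty ds\,e^{-se_k}X_k[v_s,v_s,v_s]$, Eqs.~(\ref{eq:norms}) and (\ref{eq:cubic}) give
\[
\|T_k\|\le C\int_0^\infty\frac{e^{-se_k}\,ds}{1+s}\lesssim\frac1{1+e_k}.
\]
Now $\|c_{1,k}\Psi_\theta\|\le\lambda\|T_k\|$, the same holds for spin down, and there are as many holes as particles. Thus
\begin{equation}
L^{-2}\sum_\alpha\|c_\alpha\Psi_\theta\|^2\lesssim\lambda^2,\qquad\text{so that}\qquad
\|c_i(x,s)\Psi_\theta\|\lesssim\lambda\quad(i=1,\dots,4).
\label{eq:number}
\end{equation}

\emph{Hole pairs.} The operator $Z_s$ commutes with $A^\dagger$. In the notation of Eq.~(\ref{eq:anti}),
\[
[Z_{s'}^\dagger(y),Z_s(x)]=\Delta_3\Delta_4-\Delta_3N_4-\Delta_4N_3 .
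\]
At fixed $s'$, each term of $[A,Z_s(x)]\Psi_\theta$ is therefore a convolution of $c_2c_1(y,s')\Psi_\theta$ with a kernel of bounded Fourier transform, up to bounded hole fields applied before and after the convolution. By Eqs.~(\ref{eq:norms}) and (\ref{eq:number}),
\[
\|[A,Z_s]\Psi_\theta\|\le C\int_0^\infty ds'\,\|c_2c_1(y,s')\Psi_\theta\|\le C\int_0^\infty\frac{e^{-\tau s'/2}\,ds'}{\sqrt{s'(1+s')}}\lesssim1 .
\]
Equation (\ref{eq:duhamel}) now gives, uniformly in $s\ge0$ and $\theta'\le\theta$,
\begin{equation}
U_{\theta-\theta'}Z_s(x)\Psi_{\theta'}=Z_s(x)\Psi_\theta+\Ot(\lambda).
\label{eq:Z}
\end{equation}

\emph{Expectation values.} We have $c_1[m_1]\Psi_\theta=\lambda\int_0^\theta d\theta'\,U_{\theta-\theta'}T[m_1]\Psi_{\theta'}$. Apply $c_2[m_2]$ and move it to the right. By Eq.~(\ref{eq:J}), its commutator with $U$ and its action on $\Psi_{\theta'}$ each contribute $O(\lambda^2J[m_1]J[m_2])$. What remains is its anticommutator with $T[m_1]$, to which we apply Eq.~(\ref{eq:Z}):
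\begin{gather}
c_2[m_2]c_1[m_1](x)\Psi_\theta=\theta\lambda\int_0^\infty\!ds\int dy\,\big(G_1[m_1v_s]G_2[m_2v_s]\big)(x-y)\,Z_s(y)\Psi_\theta+\Ot(\lambda^2\mathcal E),\label{eq:pp}\\
\mathcal E=J[m_1]J[m_2]+\int_0^\infty ds\,|m_1v_s|_2\,|m_2v_s|_2 .\nonumber
\end{gather}
The second term of $\mathcal E$ bounds $\int ds\,dy\,|G_1G_2|$. If $|m_1|,|m_2|\le v_{t/2}$, then $\mathcal E\lesssim1+\ln^2t$.

Next, $c_4[m_4]c_3[m_3](x)\,Z_s(y)=(\Delta_3-N_3)(\Delta_4-N_4)$. By Eq.~(\ref{eq:number}), its expectation is $\Delta_3\Delta_4+\Ot(\lambda|m_3|_2|m_4|_2)$. Consequently
\begin{equation}
\big\langle c_4[m_4]c_3[m_3]c_2[m_2]c_1[m_1](x)\big\rangle_\theta
=\theta\lambda\sump\frac{m_1m_2m_3m_4}{\omega}+\Ot\big(\lambda^2\mathcal E\,|m_3|_2|m_4|_2\big).
\label{eq:four}
\end{equation}
The choice $m_i=u$ gives $\langle Q\rangle/L^2=\lambda S+\Ot(\lambda^2)$ in the state $\Psi$.

For the kinetic term, $\partial_\theta\langle K\rangle_\theta=2\lambda\,{\rm Re}\langle[A,K]\rangle_\theta$. The operator $[A,K]$ has kernel $\tilde\omega/\omega$. It is an integral over $x$ and $t>0$ of four products of the form (\ref{eq:four}), each with one multiplier $wv_t$ and three multipliers $v_t$. For holes $w\le C$, and for particles $wv_t\le Cv_{t/2}/(t+\tau)$. The errors in Eq.~(\ref{eq:four}) therefore add up to $\Ot(\lambda^2)$ times
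\[
\int_0^\infty dt\,(1+\ln^2t)\Big(1+\frac1{t+\tau}\Big)\frac{e^{-\tau t}}{1+t}\lesssim1 .
\]
Integration over $\theta$ gives $\kappa=\lambda^2S_++\Ot(\lambda^3)$. By Eqs.~(\ref{eq:R}) and (\ref{eq:number}), both $\langle R\rangle$ and $\langle M\rangle$ are $\Ot(\lambda^2L^2)$. With Eq.~(\ref{eq:S}) we arrive at
\begin{equation}
\langle K-\lambda V_\tau\rangle/L^2\le-\lambda\rho^2-\lambda^2S+\Ot(\lambda^3).
\label{eq:soft}
\end{equation}

\emph{The squares.} It remains to show that $\langle B\rangle\lesssim\lambda^3L^2$, uniformly in $\Lambda$. With $P_t=\psi_{\downarrow t}\psi_{\uparrow t}$,
\[
b_{\uparrow t}=D_{\uparrow t}-\tfrac12g_t\psi_{\downarrow t}^\dagger P_t,\qquad
b_{\downarrow t}=D_{\downarrow t}+\tfrac12g_t\psi_{\uparrow t}^\dagger P_t .
\]
Define $\xi(x)=\lambda\int_0^1d\theta\,U_{1-\theta}Z_0(x)\Psi_\theta$, which has norm at most $C\lambda$. We claim that for $0<t\le\tau$
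\begin{equation}
D_{\uparrow t}\Psi=\tfrac12\psi_{\downarrow t}^\dagger\xi+O(\lambda t^{-1/4}),\qquad
D_{\downarrow t}\Psi=-\tfrac12\psi_{\uparrow t}^\dagger\xi+O(\lambda t^{-1/4}).
\label{eq:D}
\end{equation}

Consider $Y(x)=[D_{\uparrow t}(x),A^\dagger]-\frac12c_2^\dagger(x,t)Z_0(x)=L^{-1}\sum_ke^{ik\cdot x}Y_k$. Its Fourier components are
\[
Y_k=e_ke^{-te_k}\int_0^\infty ds\,e^{-se_k}X_k[v_s,v_s,v_s]-\tfrac12X_k[v_t,1,1],
\]
where the first term is absent if $k$ is not a particle momentum. Fix a large constant $k_0$. We apply Eq.~(\ref{eq:Xk}) in three regions.

(i) For $|k|\le k_0$, we have $\|Y_k\|\le C$.

(ii) For $k_0<|k|\le\Lambda$, the contributing momenta obey $|e_{k_2}-e_k|\le C|k|\le e_k/2$. Replace $e_{k_2}$ by $e_k$ in the particle multipliers, and replace the hole multipliers by $1$. The two terms then cancel, because $\int_0^\infty e_ke^{-2se_k}ds=1/2$. The replacement changes the particle multiplier $v_s$ by at most $Cs|k|e^{-se_k/2}$, and a hole multiplier by at most $Cs$. Hence $\|Y_k\|\le Ce^{-te_k/4}/|k|$.

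(iii) For $|k|>\Lambda$, $Y_k$ vanishes unless $|k|\le\Lambda+2\sqrt\mu$, and there $\|Y_k\|\le Ce^{-t\Lambda^2/2}$.

Summing over the three regions,
\[
\|Y\Psi_\theta\|_\av^2\le L^{-2}\sum_k\|Y_k\|^2\le C\big(1+|\ln t|+\Lambda e^{-t\Lambda^2}\big)\le Ct^{-1/2}.
\]
Insert this into Eq.~(\ref{eq:duhamel}) with $O=D_{\uparrow t}$. Moving $c_2^\dagger(x,t)$ to the left of $U_{1-\theta}$ costs $O(\lambda^2J[v_t])$, and replacing it by $\psi^\dagger_{\downarrow t}$ costs $O(\lambda)$. This proves the first part of Eq.~(\ref{eq:D}). The second follows in the same way.

The particle annihilators commute with $Z_0$, so Eq.~(\ref{eq:J}) gives $\|\psi_{\sigma t}\xi\|\le C\lambda(1+\lambda J[v_t])\le C\lambda t^{-1/4}$. Also $\|\psi_{\sigma t}\|^2=\chi(t)\le C/t$. From Eq.~(\ref{eq:D}),
\[
-\partial_tP_t\Psi=(\psi_{\downarrow t}D_{\uparrow t}-\psi_{\uparrow t}D_{\downarrow t})\Psi
=\tfrac12\sum_\sigma\psi_{\sigma t}\psi_{\sigma t}^\dagger\,\xi+O(\lambda t^{-3/4})
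=\chi(t)\,\xi+O(\lambda t^{-3/4}).
\]
Integrate from $t$ to $\tau$ and use $\int_t^\tau\chi=1/g_t-1/\lambda$. The result is
\begin{equation}
g_tP_t\Psi-\xi=g_t\big[P_\tau\Psi-\xi/\lambda+O(\lambda)\big].
\end{equation}
The bracket is $\Ot(\lambda)$. Indeed, $P_\tau\Psi=Z_0\Psi+\Ot(\lambda)$ by Eqs.~(\ref{eq:number}) and (\ref{eq:pp}), and $\xi/\lambda=Z_0\Psi+\Ot(\lambda)$ by Eq.~(\ref{eq:Z}). Combining this with Eq.~(\ref{eq:D}), we obtain
\[
\|b_{\sigma t}\Psi\|^2\lesssim\lambda^2\big(g_t^2\chi+t^{-1/2}\big).
\]
Since $g_t^2\chi=\partial_tg_t$, it follows that $\langle B\rangle/L^2\lesssim\lambda^2(\lambda+\tau^{1/2})\lesssim\lambda^3$. Together with Eqs.~(\ref{eq:reduced}) and (\ref{eq:soft}), this gives
\begin{equation}
(E-E_0)/L^2\le-\lambda\rho^2-\lambda^2S+\Ot(\lambda^3).
\label{eq:upper}
\end{equation}

\subsection{The second-order coefficient}

As $L,\Lambda\to\infty$, $S$ becomes the integral familiar from perturbation theory~\cite{Engelbrecht,He}. We evaluate it for completeness. Reverse the signs of the hole momenta, let $n_i$ be the indicator of $|k_i|<1$, and put $\omega_0=k_1^2+k_2^2-k_3^2-k_4^2$ with $k_2=k_3+k_4-k_1$. Then
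\begin{equation}
S=\int\frac{d^2k_1\,d^2k_3\,d^2k_4}{(2\pi)^6}\;n_3n_4\,(1-n_1-n_2+n_1n_2)\,\frac{e^{-\tau\omega_0}}{\omega_0}+\Ot(\tau).
\end{equation}
Here we used $u_1u_2=e^{-\tau\omega_0}[1+O(\tau)]$ and $0\le\omega-\omega_0\le4\tau$, together with the integrability of $\omega_0^{-2}$ over the allowed region. We take the four terms separately as principal values. The last three have bounded domains, so the exponential can be dropped there at a cost $O(\tau)$.

The term $n_1n_2$ vanishes, because $\omega_0$ changes sign under $(1,2)\leftrightarrow(3,4)$.

In the first term, set $p=|k_3-k_4|/2$. The integral over $k_1$ is
\[
\frac1{8\pi}\,{\rm P}\!\!\int_{-2p^2}^\infty\frac{e^{-\tau\omega_0}}{\omega_0}\,d\omega_0=\frac{\ell-\ln p^2+O(\tau)}{8\pi}.
\]
The mean of $\ln|k_3-k_4|$ over $k_4$ in the unit disk is $(k_3^2-1)/2$, whose mean over $k_3$ is $-1/4$. The first term is therefore $(\rho^2/8\pi)(\ell+\frac12+2\ln2)$.

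In the term $n_1$, use $\omega_0=2(k_3-k_1)\cdot(k_4-k_1)$ and polar coordinates centered at $k_1$. The distance to the Fermi circle in direction $\phi$ is $\varrho(\phi)=(1-k_1^2\sin^2\phi)^{1/2}-|k_1|\cos\phi$. The integrals over $k_3$ and $k_4$ give
\[
\frac12\,{\rm P}\!\!\int d\phi\,d\phi'\,\frac{\varrho(\phi)\varrho(\phi')}{\cos(\phi-\phi')}
=\frac{k_1^2}2\,{\rm P}\!\!\int d\phi\,d\phi'\,\frac{\cos\phi\cos\phi'}{\cos(\phi-\phi')}=\pi^2k_1^2 .
\]
The square roots drop out because the kernel is odd under a shift of either angle by $\pi$. Integration over $k_1$ gives $\pi^3/[2(2\pi)^6]=\rho^2/8\pi$, and the term $n_2$ is equal to it. Altogether,
\begin{equation}
S=\frac{\rho^2}{8\pi}\Big(\ell-\frac32+2\ln2\Big)+\Ot(\tau).
\end{equation}

The free energy density is $NE_{\rm FG}/L^2=\rho$. With Eq.~(\ref{eq:lambda}),
\begin{equation}
1-\lambda\rho-\frac{\lambda^2S}{\rho}
=1-\frac2{2\zeta+\ell}-\frac{2\ell-3+4\ln2}{(2\zeta+\ell)^2}+\Ot(\eta^{-3})
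=1-\frac1\zeta+\frac{3/4-\ln2}{\zeta^2}+\Ot(\eta^{-3}).
\end{equation}
The auxiliary scale $\ell$ has canceled. Substituting $\zeta=\eta+\gamma-\ln2$ and using Eqs.~(\ref{eq:lower}) and (\ref{eq:upper}) proves Theorem 2. \hfill$\square$

The coefficient of $\eta^{-2}$ is $-0.0591$, the value predicted by perturbation theory. In the parametrizations of Refs.~\cite{Galea,Shi} it is set by matching to the simulation data, and Ref.~\cite{Shi} finds $-0.0609$ in this way.

\subsection{Contact}

With the two-body part removed, Tan's contact density is given by $\mathcal C/k_F^4=\frac14f'(\eta)-e^{-2\zeta}$~\cite{Tan,Werner,Galea}. Take a sequence of $L$ and $\Lambda$ along which $E/(NE_{\rm FG})$ converges for all $\eta$. Such sequences exist because the energy is monotone in $\eta$ and locally bounded.

Each expectation value of $H$ is concave in $1/g$, and hence so is $E$. By Eq.~(\ref{eq:g}), $1/g$ becomes affine in $\eta$ as $\Lambda\to\infty$, so $f$ is concave. Its one-sided derivatives therefore lie between $[f(\eta+h)-f(\eta)]/h$ and $[f(\eta)-f(\eta-h)]/h$. By Theorem 2, both quotients equal $\eta^{-2}+\Ot(h\eta^{-3}+\eta^{-5/2}/h)$ for $1\le h\le\eta/2$. The choice $h=\eta^{1/4}$ gives
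\begin{equation}
\frac{\mathcal C}{k_F^4}=\frac1{4\eta^2}+\Ot(\eta^{-11/4}).
\end{equation}

\section{Summary and outlook}

We have written the renormalization of the contact interaction as an exact sum of squares and used it to bound the EOS of the attractive 2D Fermi gas. Theorem 1 complements the variational energies of DMC with a closed-form lower bound, which is strictly stronger than the stability bound for all $\eta>\ln2-\gamma$. Theorem 2 determines the ground-state energy through order $\eta^{-2}$ with a controlled remainder, and it fixes the leading term of the contact. Neither result involves a nodal approximation or a finite-size extrapolation.

The results have limits. In the middle of the crossover our bound lies about $0.2\,E_{\rm FG}$ below the AFQMC energies, which remain the best numerical estimates. For $\eta\le\ln2-\gamma$ we recover only the known bound $\epsilon_b/2$. The constant in Theorem 2 has not been evaluated, and we make no statement about the pairing gap.

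Several extensions suggest themselves. On the BEC side, the dimer-dimer repulsion is contained in the operator $B$ that we discarded, so a lower bound on $B$ could lead to the Bose-gas form of the EOS. Equation (\ref{eq:sos}) makes no use of the dimension, and the choice of rates in Sec.~\ref{sec:eos} could also be applied to the unitary gas. Polarized gases are a further natural target.

\begin{thebibliography}{99}
\bibitem{Levinsen} J. Levinsen and M. M. Parish, arXiv:1408.2737.
\bibitem{Makhalov} V. Makhalov, K. Martiyanov, and A. Turlapov, Phys. Rev. Lett. \textbf{112}, 045301 (2014).
\bibitem{Randeria} M. Randeria, J.-M. Duan, and L.-Y. Shieh, Phys. Rev. Lett. \textbf{62}, 981 (1989).
\bibitem{Bertaina} G. Bertaina and S. Giorgini, Phys. Rev. Lett. \textbf{106}, 110403 (2011).
\bibitem{Galea} A. Galea, H. Dawkins, S. Gandolfi, and A. Gezerlis, Phys. Rev. A \textbf{93}, 023602 (2016), arXiv:1511.05123.
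\bibitem{Schonenberg} L. M. Schonenberg, P. C. Verpoort, and G. J. Conduit, arXiv:1708.09348.
\bibitem{Shi} H. Shi, S. Chiesa, and S. Zhang, Phys. Rev. A \textbf{92}, 033603 (2015), arXiv:1504.00925.
\bibitem{Engelbrecht} J. R. Engelbrecht, M. Randeria, and L. Zhang, Phys. Rev. B \textbf{45}, 10135 (1992).
\bibitem{He} L. He, Phys. Rev. A \textbf{90}, 053633 (2014).
\bibitem{Beane} S. R. Beane, G. Bertaina, R. C. Farrell, and W. R. Marshall, arXiv:2212.05177.
\bibitem{LSS} E. H. Lieb, R. Seiringer, and J. P. Solovej, Phys. Rev. A \textbf{71}, 053605 (2005).
\bibitem{GHNS} E. L. Giacomelli, C. Hainzl, P. T. Nam, and R. Seiringer, arXiv:2409.17914 and arXiv:2505.22340.
\bibitem{HSS} C. Hainzl, F. Saxler, and R. Seiringer, \emph{The Huang-Yang formula for a two-dimensional Fermi gas: upper bound}, arXiv:2606.03356.
\bibitem{Goto} Y. Goto, \emph{Stability and thermodynamic limit of $N+M$ fermion systems with point interactions}, arXiv:2612.22150.
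\bibitem{Hastings} M. B. Hastings, \emph{Perturbation theory and the sum of squares}, arXiv:2205.12325.
\bibitem{CHN} M. R. Christiansen, C. Hainzl, and P. T. Nam, \emph{The correlation energy of the electron gas in the mean-field regime}, arXiv:2405.01386.
\bibitem{Tan} S. Tan, Ann. Phys. (N.Y.) \textbf{323}, 2952 (2008); \textbf{323}, 2971 (2008).
\bibitem{Werner} F. Werner and Y. Castin, Phys. Rev. A \textbf{86}, 013626 (2012).
\end{thebibliography}

\end{document}
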